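\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ts}{\tau^\sharp}
\newcommand{\fa}{\mathfrak{a}}

\title[A polynomial concordance obstruction]{A polynomial concordance obstruction for knots with trivial Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the instanton tau invariant of a knot is nonzero, then a nontrivial factor of its $A$-polynomial divides the $A$-polynomial of every knot smoothly concordant to it. This gives a condition of Fox--Milnor type that remains effective for knots with trivial Alexander polynomial. It also makes hyperbolic volume a concordance obstruction. For example, the topologically slice pretzel knot $P(-3,5,7)$ has the least volume in its smooth concordance class. For many hyperbolic knots $K$, we show that $K$ has the least volume among all knots whose Whitehead double is concordant to that of $K$.
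\end{abstract}

\maketitle

\section{Introduction}

Knots with trivial Alexander polynomial are topologically slice by the work of Freedman \cite{FQ}, but they generate a large subgroup $\mathcal C_\Delta$ of the smooth concordance group. Endo \cite{Endo} found a $\Z^\infty$-subgroup of $\mathcal C_\Delta$ generated by pretzel knots. Hedden and Kirk \cite{HK} found one generated by Whitehead doubles of torus knots. Kim and Park \cite{KP} used the Upsilon invariant to show that $\mathcal C_\Delta$ has a $\Z^\infty$-summand.

These results separate chosen families of knots. They say little about what all the knots in a single class must have in common. The classical statement of that kind is due to Fox and Milnor: a symmetric irreducible factor with odd exponent in the Alexander polynomial of one knot divides the Alexander polynomial of every concordant knot. On $\mathcal C_\Delta$ this statement is empty. We show that in the smooth category the $A$-polynomial of \cite{CCGLS} takes over its role.

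All concordances in this paper are smooth. Let $A_K(M,L)$ be the $A$-polynomial of $K$, without repeated factors and with the factor $L-1$ removed. Define
\[
\fa(K)=\gcd\{A_{K'}\mid K'\text{ is concordant to }K\}.
\]
This is a concordance invariant, and it equals $1$ for slice knots. Let $\ts$ be the instanton tau invariant of Baldwin and Sivek \cite{BS1}. It is nonzero for quasipositive knots that are not slice, and for alternating knots with nonzero signature.

We call a hyperbolic knot \emph{Galois-canonical} if the following holds. Every component of its $SL_2(\C)$ character variety which contains an irreducible character, and on which the trace of the longitude is not identically $\pm2$, is conjugate under $\Aut(\C)$ to a curve containing a discrete faithful character. Hyperbolic two-bridge knots with prime determinant are examples.

\begin{theoremalpha}\label{thm:A}
If $\ts(K)\neq0$, then $\fa(K)$ is not constant. If moreover $K$ is Galois-canonical, then every irreducible factor of $A_K$ other than $L+1$ divides $\fa(K)$.
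\end{theoremalpha}

The slopes of the sides of the Newton polygon of $A_K$ are boundary slopes \cite{CCGLS}. So all the knots in a concordance class with $\ts\ne0$ have a boundary slope in common.

Let $\vol(K)$ be the sum of the volumes of the hyperbolic pieces of the exterior of $K$. Let $\Wh(K)$ be the untwisted positive Whitehead double of $K$, let $\Wh^n$ be the $n$-th iterate of $\Wh$, and put $\Wh^0(K)=K$. Let $v_8=3.66\ldots$ be the volume of the Whitehead link.

\begin{theoremalpha}\label{thm:B}
Let $K$ be Galois-canonical, let $n\ge0$, and suppose that $\ts(\Wh^n(K))\neq0$. Then every knot $K'$ concordant to $\Wh^n(K)$ satisfies
\[
\vol(K')\geq\vol(K)-nv_8 .
\]
In particular, a Galois-canonical knot with $\ts\neq0$ has the least volume in its concordance class.
\end{theoremalpha}

Problem 1.38 in Kirby's list \cite{Kirby} asks whether $\Wh(K)$ can be slice when $K$ is not. More generally, one asks how much of $K$ is retained by the concordance class of $\Wh(K)$. Ordinary knot Floer homology retains almost nothing, since the $\nu^+$-equivalence class of $\Wh(K)$ depends only on whether $\tau(K)>0$. Instantons and involutive Floer homology distinguish the doubles of many families of companions \cite{HK,NST,DHMS}. In the next theorem the second companion is arbitrary.

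\begin{theoremalpha}\label{thm:C}
Let $K$ be a nontrivial strongly quasipositive knot, and let $J$ be any knot such that $\Wh(J)$ is concordant to $\Wh(K)$.
\begin{enumerate}
\item For some choice of sign, $A_K(M,L)$ and $A_J(M,\pm L)$ have a nonconstant common factor.
\item If $K$ is Galois-canonical, then $\vol(J)\geq\vol(K)$.
\end{enumerate}
\end{theoremalpha}

Thus, among strongly quasipositive Galois-canonical knots, the concordance class of the topologically slice knot $\Wh(K)$ determines the hyperbolic volume of $K$. For $\mathcal C_\Delta$ we also obtain the following.

\begin{corollaryalpha}\label{cor:D}
\leavevmode
\begin{enumerate}
\item Suppose that $|p|,|q|,|r|$ are distinct odd primes and $pq+qr+rp=-1$. Then the pretzel knot $P(p,q,r)$, which has trivial Alexander polynomial, has the least volume in its concordance class. Examples are $P(-3,5,7)$, $P(-5,7,17)$ and $P(-7,11,19)$.
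\item For every $n\geq1$ and every $V$, some $n$-fold Whitehead double is not concordant to any knot of volume at most $V$.
\end{enumerate}
\end{corollaryalpha}

The gauge theory we use is not new. It consists of Daemi's theorem on extending $SU(2)$ representations over homology cobordisms \cite{Dae}, together with results of \cite{NST,BS2}. We apply it to infinitely many surgeries on one concordance, which forces a whole curve of characters to extend over the concordance exterior. Representations of concordance exteriors with prescribed meridional holonomy were obtained from singular instantons by Imori \cite{Imori} and by Daemi, Imori, Sato, Scaduto and Taniguchi \cite{DISST}; see also \cite{IPT}. The idea of extending a flat connection and then passing to an algebraic conjugate is due, for homology spheres, to Mares, Nozaki and Taniguchi \cite{MNT}. They use it to show that graph manifolds do not generate the homology cobordism group. Working with a curve means that we never need to identify which flat connection extends.

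Our results do not settle Kirby's problem. The method says nothing about a knot whose $\pm1$-surgeries have vanishing Fr\o yshov invariant, and it does not see the orientation of a knot. We were unable to answer the following questions.

\begin{question}
Is $P(-3,5,7)$ concordant to its reverse? Trotter \cite{Trotter} showed that the two knots are not isotopic.
\end{question}

\begin{question}
Is a knot $K$ with trivial Alexander polynomial and $\fa(K)=1$ necessarily slice?
\end{question}

\section{Background}

We write $X_K$ for the exterior of $K$, $\pi_K$ for its group, $\mu$ and $\lambda$ for its meridian and longitude, and $K(r)$ for $r$-surgery on $K$.

\subsection{Instanton invariants}

Let $h$ be the instanton Fr\o yshov invariant of homology spheres. Daemi's invariant $\Gamma_Y(1)$ is a homology cobordism invariant, and it is finite when $h(Y)>0$. When finite, it decreases strictly along a homology cobordism unless the cobordism carries an $SU(2)$ representation that is nontrivial on both ends \cite[Section 1]{Dae}. Since $h(-Y)=-h(Y)$, this gives the following.

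\begin{proposition}[\cite{Dae}]\label{prop:daemi}
Let $V$ be a homology cobordism starting at a homology sphere $Y$ with $h(Y)\neq0$. Then there is a homomorphism $\pi_1(V)\to SU(2)$ that is nontrivial on $\pi_1(Y)$.
\end{proposition}

\begin{proposition}[\cite{BS2,NST}]\label{prop:h}
If $\ts(K)>0$, then $h(K(1/n))<0$ for all $n\geq1$.
\end{proposition}

\begin{proof}
The case $n=1$ is proved in \cite[Section 9]{BS2}. The manifold $K(1/(n+1))$ is obtained from $K(1/n)$ by $+1$-surgery on a parallel copy of $K$. Hence $r_{-\infty}(K(1/n))$ is nonincreasing in $n$ by \cite[Theorem 1.1]{NST}. By \cite[Corollary 1.3]{NST}, $r_{-\infty}(Y)$ is finite exactly when $h(Y)<0$.
\end{proof}

The invariant $\ts$ changes sign under mirroring and equals the slice genus on quasipositive knots \cite{BS1}. If $K$ is nontrivial and strongly quasipositive, then so is $\Wh(K)$ \cite{Rudolph}. For such $K$ we therefore have $\ts(\Wh^n(K))>0$ for all $n\geq0$.

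\subsection{The $A$-polynomial}

Let $\rho\colon\pi_K\to SL_2(\C)$ be a representation. We call $(M,L)$ an \emph{eigenvalue pair} of $\rho$ if $\rho(\mu)$ and $\rho(\lambda)$ have a common eigenvector with eigenvalues $M$ and $L$. Let $E_K\subset(\C^*)^2$ be the Zariski closure of the set of eigenvalue pairs of irreducible representations. It has dimension at most one \cite{CCGLS}. The polynomial $A_K$ defines the union of the curves in $E_K$ other than $L=1$.

The set $E_K$ is invariant under $\Aut(\C)$ and under $(M,L)\mapsto(M^{-1},L^{-1})$. It is also invariant under $M\mapsto-M$, which comes from the \emph{sign twist} of a representation by the nontrivial homomorphism $\pi_K\to\{\pm1\}$.

If $K$ is hyperbolic, then each discrete faithful character lies on a unique component of the character variety. This component is a curve, which we call \emph{canonical}. The canonical curves are related by sign twist and complex conjugation. For all large $k$, each of them contains a character that projects to a holonomy representation of $K(1/k)$ in $PSL_2(\C)$. Moreover $\vol K(1/k)\to\vol(K)$ \cite{Thurston}.

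\subsection{Volumes of representations}

For a closed oriented $3$-manifold $N$, a homomorphism $\rho\colon\pi_1(N)\to PSL_2(\C)$ has a volume $\vol(N,\rho)$. It is obtained by evaluating a class in the group cohomology of $PSL_2(\C)$ on $[N]$. We use the following standard facts \cite{Thurston,Reznikov}. Here $\|\cdot\|$ is simplicial volume, normalized to agree with hyperbolic volume, so that $\vol(K)=\|X_K\|$.

\begin{enumerate}
\item[(V1)] The volume vanishes if $\rho$ extends over an oriented $4$-manifold bounded by $N$. It is constant along paths of representations.
\item[(V2)] We have $|\vol(N,\rho)|\leq\|N\|$, with equality for the holonomy of a hyperbolic manifold.
\item[(V3)] Simplicial volume is subadditive under gluing along tori, and it does not increase under Dehn filling.
\item[(V4)] Suppose that $\rho$ kills a slope $\gamma$ on a torus $T\subset N$. If we cut $N$ along $T$ and fill both new boundary tori along $\gamma$, the total volume is unchanged.
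\end{enumerate}

Property (V4) follows from (V1). Indeed, $\rho$ extends over the cobordism obtained from $N\times I$ by attaching $S^1\times D^2\times I$ along a neighborhood of $T$, with meridian $\gamma$.

\section{Extending characters and proof of Theorem \ref{thm:A}}

Let $W$ be the exterior of a concordance starting at $K$. The meridians and longitudes of all the knots occurring as cross-sections of the concordance are identified along its boundary torus. We denote them all by $\mu$ and $\lambda$.

We call an infinite sequence of $SU(2)$ representations \emph{admissible} if each of them sends both $\mu$ and $\lambda$ to noncentral elements, and infinitely many eigenvalue pairs occur in the sequence. An $SU(2)$ representation of a knot group that does not kill $\lambda$ is nonabelian, hence irreducible. So an admissible sequence for $\pi_1(W)$ restricts to irreducible representations on every cross-section that is a knot.

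\begin{proposition}\label{prop:ext}
If $\ts(K)\neq0$, then $\pi_1(W)$ has an admissible sequence of representations.
\end{proposition}

\begin{proof}
After mirroring we may assume that $\ts(K)>0$. Performing $1/n$-surgery along the concordance gives a homology cobordism $W_n$ starting at $K(1/n)$, with
\[
\pi_1(W_n)=\pi_1(W)/\langle\!\langle\mu\lambda^n\rangle\!\rangle .
\]
By Propositions \ref{prop:daemi} and \ref{prop:h}, there is $\rho_n\colon\pi_1(W_n)\to SU(2)$ that is nontrivial on $\pi_1(K(1/n))$. This group is perfect and normally generated by $\mu$, so $\rho_n(\mu)\neq\pm1$. Since $\rho_n(\mu)=\rho_n(\lambda)^{-n}$, we also have $\rho_n(\lambda)\neq\pm1$.

Now restrict to $n=k!$, and suppose that one pair $(M,L)$ occurs for infinitely many $k$. Then $ML^{k!}=1$ for all these $k$, so $L$ is a root of unity. For large $k$ we get $L^{k!}=1$ and hence $M=1$, a contradiction. So each pair occurs only finitely often, and the sequence $\rho_{k!}$ is admissible.
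\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\mathcal F$ be a finite set of knots concordant to $K$, with $K\in\mathcal F$. Let $S(\mathcal F)$ be the set of irreducible curves, other than $L=\pm1$, that lie in $E_{K'}$ for every $K'\in\mathcal F$. This is a subset of the finite set of components of $E_K$.

By stacking concordances, we obtain one concordance that starts at $K$ and has every member of $\mathcal F$ as a cross-section. Proposition \ref{prop:ext} shows that $\bigcap_{K'\in\mathcal F}E_{K'}$ contains infinitely many points with $L\neq\pm1$. Hence $S(\mathcal F)$ is nonempty.

The finite nonempty sets $S(\mathcal F)$ decrease as $\mathcal F$ grows, so they have a common element $C$. The defining polynomial of $C$ divides $A_{K'}$ for every $K'$ concordant to $K$. This proves the first statement.

The zero set of $\fa(K)$ is invariant under $\Aut(\C)$, inversion and $M\mapsto-M$. If $K$ is Galois-canonical, these operations act transitively on the curves in $E_K$ other than $L=\pm1$. The second statement follows.
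\end{proof}

\section{Computation of character varieties}

\subsection{The Whitehead link}

Let $Z$ be the exterior of the Whitehead link, so that $X_{\Wh(J)}=Z\cup X_J$. The group $\pi_1(Z)$ is generated by $\mu$ and a meridian $y$ of the other component. It has the single relation $[\mu,\lambda]=1$, where, up to orientation conventions,
\[
\lambda=(\mu y\mu^{-1}y^{-1})(\mu y^{-1}\mu^{-1}y).
\]
Let $x$ be the longitude of the other component. The gluing identifies $x$ with the meridian of $J$ and $y$ with the longitude of $J$.

The next lemma is implicit in the known computations of the character variety of $Z$; compare \cite{HS}.

\begin{lemma}\label{lem:wh}
A representation $\pi_1(Z)\to SL_2(\C)$ with eigenvalue pair $(M,L)$, where $M^2\neq1$ and $L\neq1$, is determined by $(M,L)$ up to conjugation and the sign of the image of $y$.
\end{lemma}

\begin{proof}
Conjugate so that $\mu\mapsto\operatorname{diag}(M,M^{-1})$. Then $\lambda\mapsto\operatorname{diag}(L,L^{-1})$. Write $y\mapsto\left(\begin{smallmatrix}y_1&y_2\\y_3&y_4\end{smallmatrix}\right)$, and put
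\[
\kappa=y_2y_3,\qquad \alpha=1-M^2,\qquad \beta=1-M^{-2},\qquad P=1+\alpha\kappa,\qquad Q=1+\beta\kappa .
\]
The two factors of $\lambda$ are sent to
\[
\begin{pmatrix}P&-\alpha y_1y_2\\-\beta y_3y_4&Q\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}P&\alpha y_2y_4\\ \beta y_1y_3&Q\end{pmatrix}.
\]
Their determinants, and the first row of their product, give
\[
PQ-1=\alpha\beta\kappa y_1y_4,\qquad L=P^2-\alpha\beta\kappa y_1^2,\qquad y_2(Py_4-Qy_1)=0 .
\]
Since $L\neq1$, we have $\kappa\neq0$, and so $Py_4=Qy_1$. Therefore
\[
Ly_4=P^2y_4-y_1(PQ-1)=y_1 .
\]

We claim that $P=LQ$. If $y_4\neq0$, this follows from $Py_4=Qy_1$. If $y_4=0$, then $y_1=0$, so $L=P^2$ and $PQ=1$, and the claim holds again. The equation $P=LQ$ reads
\[
\kappa(1-M^2)(1+LM^{-2})=L-1,
\]
which determines $\kappa$. The equations $y_1=Ly_4$ and $y_1y_4=1+\kappa$ then determine $(y_1,y_4)$ up to sign. Finally $y_2y_3=\kappa\neq0$ determines $(y_2,y_3)$ up to diagonal conjugation.
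\end{proof}

\begin{lemma}\label{lem:descend}
An admissible sequence for $\pi_{\Wh(J)}$ restricts to an admissible sequence for $\pi_J$.
\end{lemma}

\begin{proof}
Let $\rho$ belong to the sequence. If $\rho(y)$ were central, then $\rho(\lambda)=1$. So $\rho(y)\neq\pm1$. It follows that $\rho$ is nonabelian on $\pi_J$, and so $\rho(x)\neq\pm1$.

The Whitehead link has a symmetry exchanging its components. Lemma \ref{lem:wh} therefore shows that an eigenvalue pair on $\langle x,y\rangle$ determines $\rho|_{\pi_1(Z)}$ up to conjugation and the sign of $\rho(\mu)$. Hence infinitely many such pairs occur.
\end{proof}

\subsection{Galois-canonical knots}

The first statement is a well-known consequence of Riley's description of the representations of two-bridge knot groups; see \cite{Riley,Burde}.

\begin{proposition}\label{prop:2bridge}
A hyperbolic two-bridge knot with prime determinant $p$ is Galois-canonical.
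\end{proposition}

\begin{proof}
The components containing irreducible characters are those of a plane curve $\Phi(t,u)=0$. Here $t=\tr\mu$, and $u$ is the trace of the product of the two generating meridians. The polynomial $\Phi\in\Z[t,u]$ is monic of degree $(p-1)/2$ in $u$ \cite{Riley}. The roots of $\Phi(0,u)$ come from the $(p-1)/2$ binary dihedral characters, which form a single Galois orbit. So $\Phi(0,u)$, and hence $\Phi$, is irreducible over $\Q$. Thus $\Aut(\C)$ permutes the components transitively.
\end{proof}

The conics in the next proof appear in Chen's description of the character varieties of odd pretzel knots \cite{Chen}.

\begin{proposition}\label{prop:pretzel}
Suppose that $|p_1|,|p_2|,|p_3|$ are distinct odd primes and $p_1p_2+p_2p_3+p_3p_1=-1$. Then $K=P(p_1,p_2,p_3)$ is Galois-canonical.
\end{proposition}

\begin{proof}
The knot $K$ has no closed essential surface \cite{Oertel}. So its meridian is not a boundary slope \cite[Theorem 2.0.3]{CGLS}. Since $K$ is not a torus knot, it is hyperbolic.

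By \cite{CS}, every component $X_0$ that contains an irreducible character is a curve, and $\tr\mu$ has a pole at each ideal point of $X_0$. Hence $X_0$ contains a character with $\tr\mu=0$. This character is irreducible, because a reducible character on $X_0$ would give a root of the Alexander polynomial \cite[Section 6]{CCGLS}. We now describe these traceless characters.

Write $p_j=2k_j+1$, with indices taken mod $3$. The group $\pi_K$ is generated by meridians $m_1,m_2,m_3$. With $x_j=m_jm_{j+1}^{-1}$, the relations are
\begin{equation}\label{eq:rel}
x_j^{k_j}m_jx_j^{-k_j}=x_{j+1}^{k_{j+1}+1}m_{j+2}\,x_{j+1}^{-k_{j+1}-1},
\end{equation}
and the longitude commuting with $m_1$ is a word in the $x_j$ \cite{Trotter}. We use the same letters for the images of these elements under a representation.

Suppose that the representation is irreducible and traceless. Then $m_j^2=-1$, so conjugation by $m_j$ or $m_{j+1}$ inverts $x_j$. The relations \eqref{eq:rel} become
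\[
x_1^{p_1}=x_2^{p_2}=x_3^{p_3}.
\]
Also $x_1x_2x_3=1$. The hypothesis on the $p_j$ shows that $H=\langle x_1,x_2,x_3\rangle$ is perfect. It is nontrivial, since the representation is nonabelian. Hence $H$ acts irreducibly, no $x_j$ is central, and the common value $x_j^{p_j}$ is a sign $\varepsilon$. We call $\varepsilon$ the \emph{type} of the character.

The traces of the $x_j$ determine the $x_j$ up to simultaneous conjugation. They then determine $m_1$ up to sign, since $m_1$ inverts $x_1$ and $x_3$. The eigenvalues of $\varepsilon x_j$ are primitive $|p_j|$-th roots of unity, and the primes $|p_j|$ are distinct. So the characters of a given type form a single orbit under $\Aut(\C)$ and the sign twist.

The same computation applies over $\C[s]/(s^2)$. In a first-order deformation through traceless representations, the $x_j^{p_j}$ remain central. So the traces of the $x_j$ are constant, and the deformation is trivial. Hence the Zariski tangent space at each of these characters has dimension at most one, and each of them lies on a unique component.

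We claim that $\tr\lambda\equiv\pm2$ on the component through a character of type $-1$. Fix its matrices $x_j$, and consider the two-dimensional vector space
\[
\Pi=\{m\in M_2(\C)\mid \tr m=\tr(x_1^{-1}m)=\tr(x_3m)\}.
\]
For $m\in\Pi$ with $\det m=1$, put $m_1=m$, $m_2=x_1^{-1}m$ and $m_3=x_3m$. These three matrices have the same trace. In a basis where $x_j=\operatorname{diag}(X,X^{-1})$, the condition $\tr m_j=\tr m_{j+1}$ gives
\[
m_j=\begin{pmatrix}Xd&b\\c&d\end{pmatrix},\qquad
m_{j+1}^{-1}=m_j^{-1}x_j=\begin{pmatrix}Xd&-b/X\\-cX&d\end{pmatrix}.
\]
Since $X^{2k_j+1}=-1$, we get $x_j^{k_j}m_jx_j^{-k_j}=m_{j+1}^{-1}$ for each $j$. It follows that both sides of \eqref{eq:rel} equal $m_{j+1}^{-1}$.

Thus the conic $\Pi\cap SL_2(\C)$ parametrizes pairwise nonconjugate irreducible representations, including the given one. The image of $\lambda$ is the same for all of them, and it commutes with all of $\Pi$. If it were not central, then $\Pi$ would equal its two-dimensional commutant. Then $\Pi$ would contain $1$, forcing $\tr x_1=2$, which is false. This proves the claim.

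So every component that contains an irreducible character and has $\tr\lambda\not\equiv\pm2$ contains a character of type $+1$. Any two such components are therefore related by $\Aut(\C)$ and the sign twist. The canonical curves are among them.
\end{proof}

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}

\begin{lemma}\label{lem:transport}
Let $K$ be Galois-canonical, and suppose that $\ts(\Wh^n(K))\neq0$. Let $W$ be the exterior of a concordance starting at $\Wh^n(K)$. For all large $k$ there is $\rho\colon\pi_1(W)\to SL_2(\C)$ such that:
\begin{enumerate}
\item the restriction of $\rho$ to $\pi_K$ projects to a holonomy representation of $K(1/k)$;
\item the meridian and longitude of $\Wh^n(K)$ have traces different from $\pm2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an admissible sequence from Proposition \ref{prop:ext}. The variety $\operatorname{Hom}(\pi_1(W),SL_2(\C))$ has finitely many irreducible components. So one component $\mathcal R$ contains an admissible subsequence. By Lemma \ref{lem:descend}, applied $n$ times, this subsequence restricts to an admissible sequence for $\pi_K$.

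Thus $\mathcal R$ maps nonconstantly into a component $X_0$ of the character variety of $K$. This component contains irreducible characters whose longitude has trace different from $\pm2$. The representation variety is defined over $\Q$, so we may apply an element of $\Aut(\C)$ and assume that $X_0$ is a canonical curve.

Condition (2) defines a nonempty Zariski open subset of $\mathcal R$. Its image in the curve $X_0$ is constructible and infinite, hence cofinite. So the image contains the character associated with $K(1/k)$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $W$ be the exterior of a concordance from $\Wh^n(K)$ to $K'$. Let $\rho$ be given by Lemma \ref{lem:transport}, and project it to $PSL_2(\C)$. By (V1), it has volume zero on
\[
\partial W=X_{\Wh^n(K)}\cup-X_{K'} .
\]
Apply (V4) to the torus $\partial X_K$ and the slope $1/k$. One resulting piece is $K(1/k)$ with its holonomy representation. The other piece $N$ is a union along tori of $n$ copies of $Z$, one copy of $X_{K'}$, and a solid torus. By (V2) and (V3),
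\[
\vol K(1/k)=|\vol(N,\rho)|\leq\|N\|\leq nv_8+\vol(K').
\]
Letting $k\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $\ts(\Wh(K))>0$. Let $W$ be the exterior of a concordance from $\Wh(K)$ to $\Wh(J)$. Then
\[
\partial W=X_K\cup Z\cup-Z\cup-X_J,
\]
where the two copies of $Z$ share the torus carrying $\mu$ and $\lambda$.

(1) Take an admissible sequence for $\pi_1(W)$. By Lemma \ref{lem:descend}, it restricts to admissible sequences for $\pi_K$ and $\pi_J$. By Lemma \ref{lem:wh}, the restrictions of each member to the two copies of $\pi_1(Z)$ are conjugate up to the sign of $y$. This sign does not affect $x$, which lies in the commutator subgroup.

So for one sign $\varepsilon$ there are infinitely many points $(X,Y)\in E_K$ with $Y\neq\pm1$ and $(X,\varepsilon Y)\in E_J$. Hence $A_K(M,L)$ and $A_J(M,\varepsilon L)$ have a nonconstant common factor.

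(2) Let $\rho$ be given by Lemma \ref{lem:transport} with $n=1$, and conjugate it so that $\rho(\mu)$ is diagonal. By Lemma \ref{lem:wh} and its proof, the restrictions of $\rho$ to the two copies of $\pi_1(Z)$ become conjugate in $PSL_2(\C)$ by a diagonal element $g$. In particular the projection of $\rho$ kills the slope $1/k$ on $\partial X_J$, as well as on $\partial X_K$.

Apply (V4) to both of these tori. We obtain $K(1/k)$, the manifold $-J(1/k)$, and the double $N$ of a Dehn filling of $Z$. The three volumes add up to zero.

Moving $g$ to $1$ through diagonal matrices deforms the representation of $\pi_1(N)$ to one that factors through the folding map of the double. The folding map kills the fundamental class of $N$, so $\vol(N,\rho)=0$. Therefore
\[
\vol K(1/k)=|\vol(J(1/k),\rho)|\leq\vol(J),
\]
and we let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
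(1) After mirroring and permuting, we may assume that $p<0<q,r$. The equation $pq+qr+rp=-1$ gives $(q+p)(r+p)=p^2-1>0$. The two factors cannot both be negative, since otherwise $|p|(q+r)>qr+1$. So all three pairwise sums of $p,q,r$ are positive.

By \cite{Rudolph}, the knot or its mirror is then strongly quasipositive, and so $\ts\neq0$. The result follows from Proposition \ref{prop:pretzel} and Theorem \ref{thm:B} with $n=0$.

(2) Consider a linear plumbing of $2g$ unknotted annuli with framings $-a_1,\dots,-a_{2g}$, where each $a_i\geq2$. Its boundary $K$ is a positive hyperbolic two-bridge knot, and in particular it is strongly quasipositive. Its volume tends to infinity with $g$, uniformly in the $a_i$ \cite{Lackenby}.

The determinant of $K$ has the form $2a_{2g}d-d'$, where $d$ and $d'$ depend only on the other $a_i$ and $\gcd(2d,d')=1$. By Dirichlet's theorem we can choose $a_{2g}$ so that the determinant is prime. Then $K$ is Galois-canonical by Proposition \ref{prop:2bridge}. Taking $g$ so large that $\vol(K)>V+nv_8$, we conclude by Theorem \ref{thm:B}.
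\end{proof}

\end{document}
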